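\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,amscd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{exa}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\HHom}{\mathcal{H}om}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\IC}{\operatorname{IC}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\ol}{\overline}

\title{Refined hyperresolutions}
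\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct categorical resolutions of singularities that are tensor
categories and are compatible with any given finite directed diagram of
morphisms. The construction also applies to algebraic stacks. For a scheme,
it presents the bounded derived category of coherent sheaves as a Verdier
quotient of the resolution. Its only input is the existence of regular
blowups. Thus it is unconditional in characteristic $0$ and for threefolds
over a perfect field, and it applies in any characteristic where this weak
form of resolution is available.
\end{abstract}

\section*{Introduction.}

Let $f:Y\to X$ be a resolution of a singular variety. The pullback functor
from the category $\D^{pf}(X)$ of perfect complexes to $\D^b(Y)$ loses
information unless the singularities of $X$ are rational. Kuznetsov and
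Lunts \cite{KL} showed how to repair this in characteristic $0$. They embed
$\D^{pf}(X)$ fully faithfully into a homologically smooth category glued from
the derived categories of finitely many smooth varieties proper over $X$.
Efimov \cite{E} proved that, for a suitable choice of parameters, $\D^b(X)$
is a Verdier quotient of this category. Kaledin and Kuznetsov \cite{KK}
described one round of the procedure, the \emph{refined blowup}, by means of
filtered sheaves, and left open the problem of iterating their description.

If one compares this with the commutative theory, three things are missing.
First, $\D^b(Y)$ is a tensor category and $f^*$ is a tensor functor, while the
gluing of \cite{KL} provides no multiplication. Second, resolutions can be
chosen compatibly with morphisms of varieties, and it is this property that
makes them useful in Hodge theory. Third, most applications only need some
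smooth birational model, whereas \cite{KL} and \cite{E} need a resolution by
a sequence of blowups with smooth centers. The difference matters in positive
characteristic, and Efimov asks in \cite{E} whether his theorem holds there.

In this paper, we supply all three. Given a finite directed diagram of
schemes $X_i$, we construct a diagram of tensor categories $\C_i$ and
compatible fully faithful tensor functors
$$
\D^{pf}(X_i)\longrightarrow\C_i .
$$
Each $\C_i$ has a finite semiorthogonal decomposition into derived categories
of regular schemes proper over $X_i$, and has $\D^b(X_i)$ as a Verdier
quotient, up to direct summands. The schemes need not be reduced, the
morphisms need not be proper or dominant, and the base need not be a field.
Except for the statement about quotients, everything holds for algebraic
stacks.

The idea is to change the order of operations. We first do all the blowups,
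keeping the nilpotents, and obtain a finite diagram of schemes with regular
reductions whose cohomology is exactly $\calo_X$. Only then do we pass to
filtered sheaves, at all vertices at once. At this point the filtration is by
powers of the nilradical, and every morphism respects it. So one filtration
is enough for the whole iteration.

The diagrams are modelled on the cubical hyperresolutions of \cite{GNPP}.
Using diagrams to build categorical resolutions is an idea of Lunts \cite{L},
who proved that diagrams of \emph{smooth} schemes suffice precisely for Du
Bois singularities. Thus the nilpotents cannot be avoided. Thickened centers
and Auslander algebras come from \cite{KL}, and the filtered description of
the latter comes from \cite{KK}. Our Lemma~\ref{push.le} is a variant of the
main localization theorem of \cite{E}. The proof we give is suggested by the
treatment of square-zero extensions in \cite[Chapter 8]{GR}.

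We should say what is not proved. In positive characteristic and dimension at
least $4$, our theorem is conditional on the existence of regular blowups. We
do not know how to replace them by alterations, so Efimov's question is
reduced to weak resolution and not settled independently of it. Resolution in
large characteristic is the subject of \cite{PS}, and \cite{HS} refers to a
recent Lean formalization of resolution of singularities. We have not
examined either, and neither is used below.

The results are stated in Section~\ref{st.sec} and proved in
Section~\ref{pf.sec}.

\section{Statements.}\label{st.sec}

Fix a Noetherian algebraic stack $S$ and a smooth cover $S'\to S$ by an
affine scheme of finite dimension. The reader may take $S=S'=\Spec k$ for a
field $k$. An \emph{$S$-scheme} is a morphism $X\to S$ that is representable
by schemes, separated and of finite type. When we say that $S$ is a scheme,
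we mean a separated one. A \emph{blowup} always has a nowhere dense center.

For a point $x\in X\times_SS'$ lying over $s\in S'$, put
$$
\delta(x)=\dim\ol{\{s\}}+\operatorname{tr.deg}k(x)/k(s).
$$
Let $\delta(X)$ be the maximum of these numbers, with $\delta(\emptyset)=-1$.
Over a field, this is the dimension. By the dimension inequality,
$\delta(x)$ drops under any non-trivial specialization. Hence $\delta(X)$
drops if we pass to a nowhere dense closed subscheme of a non-empty $X$, does
not grow if we pass to the closure of an image of $X$, and does not change
under blowups. Our hypothesis is the following.

\medskip\noindent
$(R_d)$\quad \emph{Every integral $S$-scheme $V$ with $\delta(V)\le d$ has a
blowup that is regular.}
\medskip

Nothing is required of the center or of the exceptional divisor, and the
blowup may modify the regular locus.

\begin{exa}\label{R.exa}
If $S$ is quasi-excellent over $\mathbb Q$, then $(R_d)$ holds for all $d$ by
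\cite{T}. If $S=S'=\Spec k$ with $k$ perfect, then $(R_3)$ holds. Indeed,
Chow's Lemma provides a quasiprojective blowup, and a quasiprojective variety
of dimension at most $3$ has a projective resolution by \cite{CP}. In both
cases we use that a composition of blowups is a blowup (see the proof of
Lemma~\ref{good.le}).
\end{exa}

All triangulated categories are regarded as stable $\infty$-categories, and
all functors, limits and $\Hom$'s are derived. Colimits of categories are
taken among small idempotent-complete ones. A \emph{tensor category} is a
symmetric monoidal stable category whose product is exact in each variable;
we do not require objects to be dualizable. We write $\D^b(X)$ for the
category of complexes with bounded coherent cohomology.

\begin{defn}
An $S$-scheme is \emph{good} if it has no embedded components and its
reduction is regular. The empty scheme is good.
\end{defn}

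Define finite partially ordered sets $Q_d$ by $Q_{-1}=\emptyset$ and
$$
Q_d=\{y\}\sqcup\bigl(\{e<z\}\times Q_{d-1}\bigr),
$$
with the product order on the second part and the additional relations
$(e,\alpha)<y$ for all $\alpha$. Say that a finite category $P$ is
\emph{directed} if its objects can be numbered so that every non-identity
arrow increases the number. For example, any finite partially ordered set is
directed, and so is a pair of parallel arrows.

\begin{prop}\label{hyp.prop}
Assume $(R_d)$. Let $X_i$, $i\in P$, be a diagram of $S$-schemes indexed by a
finite directed category, with $\delta(X_i)\le d$. Then there is a diagram
$Y_{i,\alpha}$ of good $S$-schemes indexed by $P\times Q_d$, with
$\delta(Y_{i,\alpha})\le d$ and with compatible proper maps
$\pi_\alpha:Y_{i,\alpha}\to X_i$, such that for every $i$, we have
\begin{equation}\label{O.eq}
\calo_{X_i}\cong\lim_{\alpha\in Q_d^{op}}\pi_{\alpha*}\calo_{Y_{i,\alpha}}.
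\end{equation}
If $S$ is a scheme, then in addition, the direct image functors induce an
equivalence
\begin{equation}\label{D.eq}
\colim_{\alpha\in Q_d}\D^b(Y_{i,\alpha})\cong\D^b(X_i).
\end{equation}
\end{prop}

We call such a diagram a \emph{refined hyperresolution}. To get rid of its
nilpotents, we use filtered modules.

Fix an integer $N\ge1$ and an $S$-scheme $Y$. Sequences
$M_0\leftarrow M_1\leftarrow\cdots$ in $\D_{qc}(Y)$ form a tensor category
under Day convolution. The associated graded functor, with $\gr_aM$ the cone
of $M_{a+1}\to M_a$, is a tensor functor. Call $M$ \emph{$a$-stable} if
$\gr_bM=0$ for $b<a$. The $N$-stable sequences form a tensor ideal. Its right
orthogonal $F(Y)$ consists of the sequences with $M_a=0$ for $a\ge N$, and
the projection onto $F(Y)$ replaces $M_a$, $a<N$, by the cone of
$M_N\to M_a$. Thus $F(Y)$ is a tensor category, by
\cite[Proposition 2.2.1.9]{HA}, and the projection does not change $\gr_a$
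for $a<N$. For $E\in\D_{qc}(Y)$ and $0\le a<N$, let $E\langle a\rangle\in F(Y)$
be the sequence equal to $E$ in degrees $\le a$ and to $0$ in the other
degrees.

Now let $\N\subset\calo_Y$ be an ideal with $\N^N=0$, and let $\ol Y$ be its
zero scheme. The powers of $\N$ form a commutative algebra $A_Y$ in $F(Y)$.
Denote by $\A(Y)$ the category of $A_Y$-modules $M$ in $F(Y)$ such that all
the $M_a$ lie in $\D^b(Y)$. This is the $N$-refined blowup of $Y$ in $\ol Y$
in the sense of \cite{KK}. When $Y$ is good, we always take $\N$ to be the
nilradical.

\begin{lemma}\label{A.le}
\begin{enumerate}
\item The category $\A(Y)$ has a semiorthogonal decomposition into $N$ copies
of $\D^b(\ol Y)$, embedded by the functors $G\mapsto G\langle a\rangle$.
\item If $S$ is a scheme, then $M\mapsto M_0$ is a Verdier localization
$\A(Y)\to\D^b(Y)$. Its kernel is generated by the cones of the maps
$G\langle a-1\rangle\to G\langle a\rangle$, with $G\in\D^b(\ol Y)$ and
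$0<a<N$.
\item For good $Y$, the categories $\A(Y)$ are tensor categories,
contravariantly functorial in $Y$. The complexes $\HHom_Y(M,M')$ of local
morphisms lie in $\D^b(Y)$. The functor $E\mapsto E\otimes A_Y$ is a fully
faithful tensor functor $\D^{pf}(Y)\to\A(Y)$, natural in $Y$.
\item If $Y$ is good and $S=\Spec k$ with $k$ perfect, then $\A(Y)$ is
homologically smooth over $k$.
\end{enumerate}
\end{lemma}

Given a refined hyperresolution, choose $N$ so that the $N$-th power of the
nilradical vanishes on every $Y_{i,\alpha}$. For $\alpha\le\beta$, write
$g:Y_{i,\alpha}\to Y_{i,\beta}$ for the transition map.

\begin{defn}
The category $\C_i$ is the lax limit of the categories $\A(Y_{i,\alpha})$,
$\alpha\in Q_d$. Its objects are families $M^\alpha\in\A(Y_{i,\alpha})$ with a
coherent system of maps $g^*M^\beta\to M^\alpha$, $\alpha\le\beta$, that need
not be invertible. The functor $\pi^*:\D^{pf}(X_i)\to\C_i$ sends $E$ to the
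family $\pi_\alpha^*E\otimes A_{Y_{i,\alpha}}$.
\end{defn}

Here is our main result.

\begin{theorem}\label{main}
Assume $(R_d)$, and let $X_i$, $i\in P$, be a finite directed diagram of
$S$-schemes with $\delta(X_i)\le d$.
\begin{enumerate}
\item The categories $\C_i$ form a diagram of tensor categories indexed by
$P^{op}$. The functors $\pi^*:\D^{pf}(X_i)\to\C_i$ form a morphism of diagrams
of tensor categories, and each of them is fully faithful.
\item Each $\C_i$ has a finite $\D^{pf}(X_i)$-linear semiorthogonal
decomposition whose components are of the form $\D^b(V)$, with $V$ regular,
proper over $X_i$, and $\delta(V)\le d$. For any $M,M'\in\C_i$, the complex
$\HHom_{X_i}(M,M')$ lies in $\D^b(X_i)$.
\item If $S=\Spec k$ with $k$ perfect, then $\C_i$ is homologically smooth.
It is homologically proper whenever $X_i$ is proper.
\item If $S$ is a scheme, then the functor
$$
\pi_*=\HHom_{X_i}(\pi^*\calo_{X_i},-):\C_i\to\D^b(X_i)
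$$
is a Verdier localization up to direct summands, and its kernel is generated
by one object.
\end{enumerate}
\end{theorem}

By Example~\ref{R.exa}, the theorem holds unconditionally in characteristic
$0$. In particular, taking $S=X$, we obtain a tensor categorical resolution
of any algebraic stack $X$ of finite type over a field of characteristic $0$,
with no restriction on the stabilizers. We also record what happens over a
field of arbitrary characteristic.

\begin{corr}\label{corr}
Let $k$ be a perfect field for which $(R_d)$ holds; this is always the case
if $d\le3$. Let $X$ be a separated scheme of finite type over $k$ with
$\dim X\le d$. If $X$ is proper, then $\D^{pf}(X)$ is a full tensor
subcategory of a smooth and proper tensor category. For any such $X$, proper
or not, $\D^b(X)$ is up to direct summands the quotient of a smooth and proper
category by a subcategory generated by one object.
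\end{corr}

\begin{remark}
For a single reduced $X$, the proof allows one to take any regular blowup
$Y\to X$ as the vertex $Y_y$, and then all the other vertices lie over its
center. Since $y$ is maximal in $Q_d$, one may also replace $\A(Y)$ by its
tensor subcategory $\D^{pf}(Y)=\D^b(Y)$, with no change in the proofs. The
resulting resolution is birational: away from the center, it coincides with
$\D^{pf}(X)$.
\end{remark}

\section{Proofs.}\label{pf.sec}

We begin with two facts about blowups. The first says that the thickened
center of a blowup can be enlarged at will. The ideal $\fa$ in it is
arbitrary, and this freedom is what gives us functoriality.

\begin{lemma}\label{serre.le}
Let $f:Y\to X$ be the blowup of an $S$-scheme in an ideal $I$, and let
$\fa\subset\calo_X$ be any ideal. Then there is $n\ge1$ such that the map
$$
I^a\fa^m\to f_*(I^a\fa^m\calo_Y)
$$
is an isomorphism in the derived category for all $a\ge n$ and all $m\ge0$.
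In particular, $J=I^n\fa$ satisfies $J^m\cong f_*(J^m\calo_Y)$ for all
$m\ge1$.
\end{lemma}

\begin{proof}
By flat base change and quasicompactness, we may assume that $X=\Spec B$.
Choose $r\geq1$ generators of $I$ and $s$ generators of $\fa$. They make
$M=\bigoplus_{a,m}I^a\fa^m$ a finitely generated bigraded module over
$B[x_1,\dots,x_r,y_1,\dots,y_s]$. For fixed $m$, the graded module
$\bigoplus_aI^a\fa^m$ defines the sheaf $\fa^m\calo_Y$ on
$Y\subset\mathbb P^{r-1}_B$, and the $a$-th twist of this sheaf is
$I^a\fa^m\calo_Y$. So the fiber of our map is the part of bidegree $(a,m)$ of
the local cohomology complex $R\Gamma_{(x)}(M)$.

Resolve $M$ by finitely generated free bigraded modules $F_l$. The local
cohomology of $F_l$ sits in cohomological degree $r$. It vanishes in bidegree
$(a,m)$ as soon as $a$ is at least the largest $x$-degree of a generator of
$F_l$. The group $H^j_{(x)}(M)$ vanishes unless $0\le j\le r$, and in that
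range it is a subquotient of $H^r_{(x)}(F_{r-j})$. Only $F_0,\dots,F_r$ are
involved, so we get a bound $n$ independent of $m$.
\end{proof}

\begin{lemma}\label{good.le}
Assume $(R_d)$. Let $X$ be an $S$-scheme with $\delta(X)\le d$, and suppose
given finitely many ideals on $X$ with nowhere dense zero loci. Then $X$ has
a good blowup on which all these ideals become invertible.
\end{lemma}

\begin{proof}
Recall why a composition of blowups is a blowup. Let $f:Y\to X$ be the blowup
in $I$, and let $K\subset\calo_Y$ be an ideal. For $n\gg0$, the sheaf
$K'=R^0f_*(KI^n)$ is contained in $I^n$ and generates $KI^n$. Hence the
blowup of $Y$ in $K$ is the blowup of $X$ in $IK'$.

Now blow up the given ideals, an ideal defining the union of the embedded
components, and the ideals $I_T+I_{T'}$ for all pairs of distinct reduced
irreducible components $T,T'$. The complement of the exceptional divisor is
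schematically dense, so the result has no embedded components, and further
blowups do not create any. Its irreducible components are disjoint. Apply
$(R_d)$ to the reduction of each of them, and blow up the preimages of the
resulting ideals. The reduction of a blowup is the blowup of the reduction,
so we obtain a good scheme.
\end{proof}

We will use the following criterion twice. Suppose that a $k$-linear category
has a semiorthogonal decomposition $\langle\D_1,\D_2\rangle$ with smooth
components, and that
\begin{equation}\label{corep}
\Hom(M,-)|_{\D_2}\text{ is corepresentable for every }M\in\D_1.
\end{equation}
Then it is smooth. Indeed, the gluing bimodule is perfect over $\D_2$, hence
perfect as a bimodule because $\D_1$ is smooth \cite[Lemma 2.8]{TV}, and a
gluing of smooth categories along a perfect bimodule is smooth
\cite[Theorem 3.24]{LS}.

\begin{proof}[Proof of Lemma~\ref{A.le}.]
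For an $A_Y$-module $M$, the object $\gr M$ is a module over $\gr A_Y$, whose
degree $0$ part is $\calo_{\ol Y}$. So each $\gr_aM$ is a complex on $\ol Y$.
For $G\in\D^b(\ol Y)$, we regard $G\langle a\rangle$ as a module through the
map $A_Y\to\calo_{\ol Y}\langle0\rangle$.

If $M$ is $a$-stable, then so is
$\ol M=M\otimes_{A_Y}\calo_{\ol Y}\langle0\rangle$, and
$\gr_a\ol M=\gr_aM$. Both claims follow by applying $\gr$. Therefore
$$
\Hom(M,G\langle a\rangle)=\Hom_{F(\ol Y)}(\ol M,G\langle a\rangle)
=\Hom_{\ol Y}(\gr_aM,G).
$$
Thus on the subcategory $\A_a\subset\A(Y)$ of $a$-stable modules, $\gr_a$ is
left-adjoint to $G\mapsto G\langle a\rangle$, and the counit is invertible.
This gives $\A_a=\langle\D^b(\ol Y),\A_{a+1}\rangle$. Since $\A_0=\A(Y)$ and
$\A_N=0$, we have proved~(1).

Consider the free modules $P_a(E)=A_Y\otimes E\langle a\rangle$ for
$E\in\D^{pf}(Y)$. Put $P_a=P_a(\calo_Y)$, and $P_a(E)=0$ for $a\ge N$. We have
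\begin{equation}\label{free}
\Hom(P_a(E),M)=\Hom(E,M_a),\qquad P_a\otimes_{A_Y}P_b=P_{a+b}.
\end{equation}
For $a,b<N$, the complex $\HHom_Y(P_a,P_b)$ is the sheaf
$\N^{a-b}/\N^{N-b}$, where $\N^c=\calo_Y$ for $c\le0$. On an affine scheme,
the $P_a$ are compact generators of the category of all $A_Y$-modules. Hence
for a scheme $Y$, the category $\A(Y)$ is the bounded derived category of
coherent modules over the Auslander algebra
$\Lambda=\bigoplus_{a,b}\N^{a-b}/\N^{N-b}$.

The functor $M\mapsto M_0$ is multiplication by an idempotent
$\epsilon\in\Lambda$ with $\epsilon\Lambda\epsilon=\calo_Y$. On coherent
modules it is a Serre quotient, so it is a Verdier quotient on bounded derived
categories \cite[Theorem 3.2]{M}. The kernel of
$\Lambda\to\calo_{\ol Y}^{\,N}$ is nilpotent. So a coherent module killed by
$\epsilon$ is an iterated extension of sheaves $G$ on $\ol Y$, each placed in
a single degree $a>0$. These are cones of the form listed in (2), which
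proves (2).

Assume now that $Y$ is a good scheme. We claim that $\A_a$ is generated, as a
thick subcategory, by the $P_b(E)$ with $b\ge a$. Argue by descending
induction on $a$. The fiber of the map
$P_a(E)\to(E|_{\ol Y})\langle a\rangle$ lies in $\A_{a+1}$. The restrictions
$E|_{\ol Y}$ generate $\D^{pf}(\ol Y)$, since $\ol Y\to Y$ is affine, and
$\D^{pf}(\ol Y)=\D^b(\ol Y)$, since $\ol Y$ is regular. This proves the
claim.

Any morphism $g:Y'\to Y$ of good $S$-schemes sends the nilradical into the
nilradical, so it gives a map of algebras $g^*A_Y\to A_{Y'}$. These maps are
compatible with compositions. Higher coherences are automatic, because the
sources are connective and the targets are discrete. Extension of scalars is
a tensor functor that sends $P_a$ to $P_a$. Boundedness and coherence can be
checked on smooth affine charts. So the claim and \eqref{free} show that
$\A(Y)$ is closed under tensor products and pullbacks, and that local
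morphisms lie in $\D^b(Y)$. Finally, $(E\otimes A_Y)_0=E$ because $\N^N=0$,
so $E\mapsto P_0(E)$ is fully faithful by \eqref{free}. This proves (3).

For (4), the scheme $\ol Y$ is smooth, hence so is $\D^b(\ol Y)$. For
$M\in\A_{a+1}$ we have $M_a=M_{a+1}$, so the restriction of $\Hom(P_a(E),-)$
to $\A_{a+1}$ is corepresented by $P_{a+1}(E)$. By the claim, \eqref{corep}
holds for the decomposition of $\A_a$, and we conclude by induction.
\end{proof}

The next lemma is only needed for \eqref{D.eq} and Theorem~\ref{main}~(4).
For a separated Noetherian scheme $W$, put $\IC(W)=\Ind\D^b(W)$. The bounded
below part of $\IC(W)$ is the usual category $\D^+_{qc}(W)$, see \cite{Kr}.
For a proper map $p$, the functor $p_*$ on $\IC$ has finite cohomological
amplitude and a colimit-preserving right adjoint $p^!$. So both preserve
bounded below objects, and agree on them with the functors of Grothendieck
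duality. We also recall that $\Ind$ of a colimit of small categories is the
limit of their $\Ind$-completions along the right adjoints. Every object of
this limit is the colimit of the images of its components.

\begin{lemma}\label{push.le}
Let $f:Y\to X$ be a proper map of separated Noetherian schemes. Let
$Z\subset X$ be the closed subscheme defined by an ideal $J$, and put
$E=Y\times_XZ$. Assume that $f$ is an isomorphism over $U=X\setminus Z$, and
that $J^m\cong f_*(J^m\calo_Y)$ for all $m\ge1$. Then the square of direct
image functors
$$
\begin{CD}
\D^b(E) @>>> \D^b(Y)\\
@VVV @VVV\\
\D^b(Z) @>>> \D^b(X)
\end{CD}
$$
is a pushout.
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $W\subset W'$ be a closed subscheme whose ideal $I_W$ has
square zero. Apply Lemma~\ref{A.le}~(1),~(2) to $W'$ with $\N=I_W$ and $N=2$.
The category $\A(W')$ is glued from two copies of $\D^b(W)$ along the
bimodule
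$$
B_W(F,G)=\Hom(F\langle0\rangle,G\langle1\rangle).
$$
The maps $G\langle0\rangle\to G\langle1\rangle$ give a morphism
$\Delta_W\to B_W$ from the diagonal bimodule, and $\D^b(W')$ is obtained by
inverting these maps. Consequently, an exact functor out of $\D^b(W')$ is the
same thing as an exact functor $\varphi$ out of $\D^b(W)$ together with an
extension of $\Delta_W\to\Hom(\varphi-,\varphi-)$ to $B_W$.

Let us compute the cone of $\Delta_W\to B_W$. The cone $\kappa G$ of
$G\langle0\rangle\to G\langle1\rangle$ is $G$ placed in degree $1$. So
$\Hom(M,\kappa G)=\Hom_W(\gr_1\ol M,G)$, with $\ol M$ as in the previous
proof. For $M=F\langle0\rangle$, the bar resolution over
$\gr A_{W'}=\calo_W\oplus I_W$ gives $\gr_1\ol M=F\otimes I_W[1]$. Hence the
cone is the bimodule
$$
(F,G)\mapsto\Hom_W(F\otimes I_W,G)[-1].
$$
Identify bimodules over $\D^b(W)$ with colimit-preserving endofunctors of
$\IC(W)$. Then this cone is $V_W[-1]$, where $V_W$ is given by
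$\HHom_W(I_W,-)$ on bounded below objects.

\emph{Step 2.} Let $Z_m\subset X$ and $E_m\subset Y$ be the subschemes
defined by $J^m$, $m\geq1$, and let $p:E_m\to Z_m$ be the induced map. The
ideals $I_Z$ of $Z_m\subset Z_{m+1}$ and $I_E$ of $E_m\subset E_{m+1}$ have
square zero, and $I_Z\cong p_*I_E$ by assumption.

The constructions of Step 1 are compatible with direct images. Extension of
scalars along $p_*$ in both variables sends a bimodule $V$ to $p_*Vp^!$. So
we obtain a square
$$
\begin{CD}
p_*\Delta_{E_m}p^! @>>> p_*B_{E_m}p^!\\
@VVV @VVV\\
\Delta_{Z_m} @>>> B_{Z_m}.
\end{CD}
$$
Evaluate the map between the horizontal cones on $G\in\D^b(Z_m)$. Up to a
shift, we get the duality map
$$
p_*\HHom(I_E,p^!G)\to\HHom(p_*I_E,G)=\HHom(I_Z,G),
$$
and this is an isomorphism. Thus the square of bimodules is a pushout. By the
universal property of Step 1, $\D^b(Z_{m+1})$ is the pushout of $\D^b(Z_m)$
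and $\D^b(E_{m+1})$ under $\D^b(E_m)$.

The colimits of $\D^b(Z_m)$ and $\D^b(E_m)$ over $m$ are the full
subcategories $\D^b_Z(X)$ and $\D^b_E(Y)$ of complexes with the indicated
supports. Composing the pushouts and passing to the colimit, we obtain
$$
\mathcal P:=\D^b(Y)\sqcup_{\D^b(E)}\D^b(Z)
\cong\D^b(Y)\sqcup_{\D^b_E(Y)}\D^b_Z(X).
$$

\emph{Step 3.} Let $L:\Ind\mathcal P\to\IC(X)$ be the natural functor, with
right adjoint $R$. By the first description of $\mathcal P$ and duality, for
$G\in\D^b(X)$ we have
$$
LR(G)=\HHom\bigl(f_*\calo_Y\times_{f_*\calo_E}\calo_Z,\,G\bigr).
$$
The fiber product is $\calo_X$ by our assumption for $m=1$. Since $L$ and $R$
preserve colimits, the counit $LR\to\operatorname{id}$ is invertible.

It remains to see that $L$ kills no non-zero object. By the second
description, an object of $\Ind\mathcal P$ is a pair $F\in\IC(Y)$,
$G\in\Ind\D^b_Z(X)$ with an isomorphism $\Gamma_EF\cong f^!G$. Here
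$\Gamma_EF$ is the part of $F$ supported on $E$. There is an exact triangle
$$
G\to L(F,G)\to f_*(F/\Gamma_EF).
$$
If $L(F,G)=0$, then restricting to $U$ gives $F|_U=0$, that is,
$F=\Gamma_EF$. The triangle then gives $G=0$, and so $F=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{hyp.prop}.]
We use induction on $d$, for all $P$ at once. If $d=-1$, all the schemes are
empty, and there is nothing to prove. Let $d\ge0$.

\emph{Step 1: the good part.} Let $\Sigma_i$ be the set of integral closed
subschemes of $X_i$ that are closures of images of irreducible components of
some $X_j$ under some arrow $j\to i$. It is finite, and it contains the
irreducible components of $X_i$. An arrow $i\to i'$ sends $T\in\Sigma_i$ to
the closure $T'\in\Sigma_{i'}$ of its image.

Choose $l\geq1$ such that for every irreducible component $T$ of every $X_j$,
the ideal $I_T^l$ vanishes at the generic point of $T$. For $T\in\Sigma_i$,
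let $X_{i,T}\subset X_i$ be the subscheme defined by $I_T^l$, with its
embedded components removed. The map $X_i\to X_{i'}$ sends a dense open part
of $X_{i,T}$ into $X_{i',T'}$. This part is schematically dense, so we get a
dominant map $X_{i,T}\to X_{i',T'}$.

We construct good blowups $Y_{i,T}\to X_{i,T}$, treating the targets of
arrows before their sources. Suppose this has been done for the targets of
all non-identity arrows $i\to i'$. Pull back to $X_{i,T}$ the ideals of the
centers of the blowups $Y_{i',T'}\to X_{i',T'}$. By dominance, their zero loci
are nowhere dense. We need them to become invertible on $Y_{i,T}$.

If $T$ is not a component of $X_i$, apply Lemma~\ref{good.le} to $X_{i,T}$.
The components are treated together. Take the preimages in $\calo_{X_i}$ of
the ideals in question, and apply Lemma~\ref{good.le} to $X_i$. This gives a
good blowup $Y_i^0\to X_i$ in some ideal $I_i$. Let $Y_{i,T}$ be the
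connected component of $Y_i^0$ that dominates $T$. It has no embedded
components, and it agrees generically with the strict transform of $X_{i,T}$.
So it is equal to this strict transform, and is a blowup of $X_{i,T}$.

By the universal property of blowups, each map $X_{i,T}\to X_{i',T'}$ lifts
uniquely to a map $Y_{i,T}\to Y_{i',T'}$. Therefore the good schemes
$$
Y_i=\bigsqcup_{T\in\Sigma_i}Y_{i,T}=Y_i^0\sqcup L_i
$$
form a diagram indexed by $P$, with compatible proper maps $f:Y_i\to X_i$.

\emph{Step 2: the centers.} We construct closed subschemes $Z_i\subset X_i$
with $\delta(Z_i)<d$, now treating the sources of arrows before their
targets. Consider the scheme-theoretic union of the following subschemes of
$X_i$: the $X_{i,T}$ for those $T\in\Sigma_i$ that are not components, and
the scheme-theoretic images of the $Z_j$ under all non-identity arrows
$j\to i$. This union has $\delta<d$. Let $\fa_i$ be its ideal. Apply
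Lemma~\ref{serre.le} to $Y_i^0\to X_i$ and $\fa_i$, and let $Z_i$ be the zero
scheme of the resulting ideal $J_i=I_i^n\fa_i$.

Then $\delta(Z_i)<d$, and the $Z_i$ form a subdiagram of the $X_i$. Hence the
schemes $E_i=Y_i\times_{X_i}Z_i$ also form a diagram. A component of $Y_i$
with $\delta=d$ cannot map into $Z_i$, so $\delta(E_i)<d$. The ideal $J_i$
vanishes on $L_i$. Therefore $f$ is an isomorphism outside $Z_i$, and
$$
J_i^m\cong f_*(J_i^m\calo_{Y_i}),\qquad m\ge1.
$$
For $m=1$, this says that
\begin{equation}\label{sq}
\calo_{X_i}\cong f_*\calo_{Y_i}\times_{f_*\calo_{E_i}}\calo_{Z_i}.
\end{equation}
If $S$ is a scheme, then Lemma~\ref{push.le} also applies.

\emph{Step 3: the induction.} The maps $E_i\to Z_i$ form a diagram indexed by
the finite directed category $P\times\{e<z\}$, and its terms have
$\delta\le d-1$. By induction, it has a refined hyperresolution
$E_{i,\alpha}\to Z_{i,\alpha}$, $\alpha\in Q_{d-1}$. Put
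$$
Y_{i,y}=Y_i,\qquad Y_{i,(e,\alpha)}=E_{i,\alpha},\qquad
Y_{i,(z,\alpha)}=Z_{i,\alpha}.
$$
Together with the maps $E_{i,\alpha}\to E_i\to Y_i$, these form a diagram
indexed by $P\times Q_d$.

Every chain in $Q_d$ lies in $Q'=\{y\}\cup(\{e\}\times Q_{d-1})$ or in
$Q''=\{e<z\}\times Q_{d-1}$. So the nerve of $Q_d$ is glued from the nerves
of $Q'$ and $Q''$ along that of $\{e\}\times Q_{d-1}$. Moreover, $y$ is the
largest element of $Q'$, and $\{z\}\times Q_{d-1}$ is cofinal in $Q''$. By
induction, the limit in \eqref{O.eq} is therefore the right-hand side of
\eqref{sq}, and the colimit in \eqref{D.eq} is the pushout of
Lemma~\ref{push.le}. This proves both statements.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}.]
By Lemma~\ref{A.le}~(3), the categories $\A(Y_{i,\alpha})$ form a diagram of
tensor categories, and it receives a map from the diagram $\D^{pf}(X_i)$.
Taking the lax limit over $Q_d$ is a functor that preserves products. So it
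sends commutative monoids to commutative monoids, and it equips the $\C_i$
with the pointwise tensor product. The functor $\pi^*$ factors through the
ordinary limit, which is a full tensor subcategory of the lax one. This
proves everything in (1) except full faithfulness.

From now on we fix $i$ and drop it from the notation. The structure maps of
$\pi^*E$ are invertible, so \eqref{free} gives
$$
\Hom(\pi^*E,M)=\lim_\alpha\Hom(\pi_\alpha^*E,M^\alpha_0)
=\Hom\bigl(E,\lim_\alpha\pi_{\alpha*}M^\alpha_0\bigr).
$$
Thus $\pi_*M=\lim_\alpha\pi_{\alpha*}M_0^\alpha$. By the projection formula
and \eqref{O.eq}, the map $E\to\pi_*\pi^*E$ is an isomorphism. So $\pi^*$ is
fully faithful.

For a subset $Q\subset Q_d$, let $\C(Q)$ be the lax limit over $Q$.
Evaluation at $\beta\in Q$ has a left adjoint $F_\beta$. The object
$F_\beta M$ has components $g^*M$ at $\alpha\le\beta$ and $0$ elsewhere. Let
$\beta$ be maximal in $Q$. Then extension by zero gives a semiorthogonal
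decomposition
\begin{equation}\label{sod}
\C(Q)=\langle\A(Y_\beta),\C(Q\setminus\beta)\rangle .
\end{equation}
Iterating this and using Lemma~\ref{A.le}~(1), we obtain the decomposition in
(2). It also follows that the objects $F_\beta M$ generate $\C$. We have
$$
\HHom_X(F_\beta M,M')=\pi_{\beta*}\HHom_{Y_\beta}(M,M'^{\beta}).
$$
This lies in $\D^b(X)$ by Lemma~\ref{A.le}~(3), since $\pi_\beta$ is proper.
We have proved (2), and with it the properness in (3).

In \eqref{sod}, let $M'\in\C(Q\setminus\beta)$ be the fiber of the map from
$F_\beta M$ to the extension of $M$ by zero. There are no maps from
$F_\beta M$ to $\C(Q\setminus\beta)$. So on that subcategory, $\Hom(M,-)$ is
corepresented by $M'[1]$. Thus \eqref{corep} holds, and smoothness follows by
induction from Lemma~\ref{A.le}~(4).

It remains to prove (4). The maps $g$ are proper, so $g^*$ has a right
adjoint $g_*:\A(Y_\alpha)\to\A(Y_\beta)$ given by the termwise direct image.
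Hence evaluation at $\alpha$ has a right adjoint $R_\alpha:\A(Y_\alpha)\to\C$.
The object $R_\alpha M$ has components $g_*M$ at $\beta\ge\alpha$ and $0$
elsewhere. These objects generate $\C$, and
$$
\Hom(R_\alpha M,R_\beta M')=
\begin{cases}\Hom(g_*M,M'),&\alpha\le\beta,\\0,&\text{otherwise.}\end{cases}
$$
An object of $\Ind\C$ is a module over this generating subcategory. In other
words, it is a family $H^\alpha\in\Ind\A(Y_\alpha)$ with a coherent system of
maps $g^!H^\beta\to H^\alpha$, where $g^!$ is right-adjoint to $g_*$.

Let $\mathcal K\subset\C$ be the thick subcategory generated by objects of
two kinds: the cones of the natural maps $R_\alpha M\to R_\beta g_*M$, and
the objects $R_\alpha M$ with $M_0=0$. A family $H^\alpha$ is right
orthogonal to the first kind if and only if all the maps
$g^!H^\beta\to H^\alpha$ are invertible. By Lemma~\ref{A.le}~(2), it is right
orthogonal to the second kind if and only if each $H^\alpha$ lies in the full
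subcategory $\IC(Y_\alpha)\subset\Ind\A(Y_\alpha)$. The functor
$M\mapsto M_0$ commutes with direct images, so these embeddings commute with
$g^!$. Therefore
$$
\Ind(\C/\mathcal K)\cong\lim_\alpha\IC(Y_\alpha)
\cong\Ind\bigl(\colim_\alpha\D^b(Y_\alpha)\bigr).
$$
By adjunction, $\pi_*R_\alpha M=\pi_{\alpha*}M_0$. So $\pi_*$ kills
$\mathcal K$, and on the idempotent completion of $\C/\mathcal K$ it induces
the functor \eqref{D.eq}, which is an equivalence.

Finally, each category $\D^b(\ol Y_\alpha)=\D^{pf}(\ol Y_\alpha)$ is generated
by one object \cite[Theorem 3.1.1]{BV}. By Lemma~\ref{A.le}~(1),~(2), the
same holds for $\A(Y_\alpha)$ and for the kernel of $M\mapsto M_0$. Since
$Q_d$ is finite, it holds for $\mathcal K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corr}.]
For proper $X$, this is part of Theorem~\ref{main}. In general, use Nagata's
Theorem to embed $X$ as a dense open subscheme of a proper scheme $X'$, and
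let $W$ be the reduced complement. Then $\D^b(X)$ is the quotient of
$\D^b(X')$ by the subcategory generated by the image of $\D^b(W)$. By
Theorem~\ref{main} applied to $W$, the category $\D^b(W)$ is generated by one
object. It remains to apply Theorem~\ref{main} to $X'$ and compose the two
localizations.
\end{proof}

\end{document}
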